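\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\MinA}{\operatorname{MinA}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\VF}{\mathcal{VF}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Scalar curvature and volume preserving limits]
{Losing and Keeping Positive Scalar Curvature in Volume Preserving Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

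\begin{abstract}
Basilio, Dodziuk and Sormani found three manifolds of positive scalar curvature
whose volume preserving intrinsic flat limit has negative scalar curvature, in
the sense of volumes of balls, at one singular point. We construct three spheres
with $\Scal\ge6$, all of whose closed minimal surfaces have area at least
$4\pi-o(1)$, for which this happens at every point of the limit. If volume may be
lost, the limit can be any smooth metric below the round one. We then show that
these two features cannot be combined. In every dimension, a lower bound on
scalar curvature passes to the smooth part of a volume preserving intrinsic flat
limit.
\end{abstract}

\maketitle

\section{Introduction}

The scalar curvature of a Riemannian three manifold can be read off from the
volumes of small balls:
\begin{equation}\label{test}
\Scal(p)=30\lim_{r\to0}Q(p,r),\qquad
Q(p,r)=\frac{\frac43\pi r^3-\mathcal H^3(B(p,r))}{\frac43\pi r^5}.
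\end{equation}
The quotient $Q$ makes sense in any metric space, so it can be used to test
limits of manifolds.

Gromov asked which weak notions of convergence respect a bound $\Scal\ge\kappa$,
and proposed intrinsic flat convergence as a candidate \cite{Gr-Plateau}. The
bound does survive $C^0$ convergence of metric tensors to a smooth limit
\cite{Gr-Dirac,Bam}. Basilio, Dodziuk and Sormani \cite{BDS} sewed tunnels along a
great circle of $\Sp^3$ to obtain manifolds of positive scalar curvature that
converge in the Gromov--Hausdorff, metric measure and volume preserving intrinsic
flat ($\VF$) senses to a space with $Q(p_0,r)\to-\infty$ at one point $p_0$; see
also \cite{BS,BKS}. They conjectured that $\lim Q\ge0$ at all points of an
intrinsic flat limit if $\MinA$, the infimum of the areas of closed minimal
surfaces, is bounded away from zero.

Kazaras and Xu \cite{KX1,KX2} disproved this conjecture with their drawstrings.
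Their examples with a lower bound on $\MinA$ shrink one fixed submanifold of
codimension two and leave the geometry elsewhere locally unchanged. When no bound
on $\MinA$ is required, smooth limits with negative scalar curvature are known
under uniform convergence of distances \cite{LT,KX2} and under intrinsic flat
convergence \cite{KS}.

Our first theorem keeps all three convergences of \cite{BDS}, adds a bound on
$\MinA$, and replaces the point $p_0$ by the whole space. We write $g_0$, $d_0$
and $\vol_0$ for the metric, distance and volume measure of the unit sphere
$\Sp^3$.

\begin{thm}\label{thm-every}
There are smooth metrics $g_j$ on $\Sp^3$ with
\begin{equation}\label{bounds}
\Scal_{g_j}\ge6,\qquad \liminf_{j\to\infty}\MinA(g_j)\ge4\pi,\qquad
\Vol(g_j)\to2\pi^2,
\end{equation}
that converge in the Gromov--Hausdorff, metric measure and $\VF$ senses to a
geodesic space $Y=(\Sp^3,d)$ with $\frac12d_0\le d\le d_0$, such that
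\[
\lim_{r\to0}Q(p,r)=-\infty\qquad\text{for every }p\in Y.
\]
\end{thm}

The same construction gives smooth limits if the volume is allowed to drop.

\begin{thm}\label{thm-smooth}
Let $h\le g_0$ be any smooth Riemannian metric on $\Sp^3$. There are smooth
metrics $g_j$ satisfying \eqref{bounds} that converge to $(\Sp^3,h)$ in the
Gromov--Hausdorff and intrinsic flat senses.
\end{thm}

After scaling, every metric on $\Sp^3$ is therefore a limit of metrics of positive
scalar curvature with $\MinA$ bounded below. For $h\ne g_0$ no subsequence
converges in the $\VF$ sense, contrary to the MinA Scalar Compactness Conjecture
\cite[Conjecture 4.1]{Sor}. Both theorems also contradict the sphere stability
conjecture of Marques and Neves \cite[Conjecture 9.1]{Sor}.

The strongest conceivable example would combine the two theorems. It would be a
$\VF$ limit of manifolds with positive scalar curvature that is smooth and has
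negative scalar curvature somewhere. We prove that there is none. The regular
points of a limit space are those near which it is a smooth Riemannian manifold
(Definition~\ref{def-regular}).

\begin{thm}\label{thm-main}
Let $n\ge2$ and $\kappa\in\R$. Suppose that closed oriented Riemannian manifolds
$M_j^n$ with $\Scal\ge\kappa$ converge in the $\VF$ sense to an integral current
space $M_\infty$. Then $\Scal(p)\ge\kappa$ at every regular point $p$ of
$M_\infty$.
\end{thm}

So a closed oriented Riemannian manifold is a $\VF$ limit of closed manifolds with
$\Scal\ge\kappa$ if and only if it has $\Scal\ge\kappa$ itself. Nothing is assumed
about topology, spin structures, diameters, isoperimetric constants or $\MinA$.
Convergence of volume cannot be relaxed to a small loss of volume: by Lohkamp
\cite{Loh}, the metric $h$ in Theorem~\ref{thm-smooth} can have $\Scal_h<0$
everywhere and be arbitrarily $C^0$ close to $g_0$. The proof of
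Theorem~\ref{thm-main} also gives the following.

\begin{cor}\label{cor-measure}
Let $g_j$ and $h$ be smooth metrics on a closed manifold $M^n$, $n\ge2$. Suppose
that $g_j\to h$ in measure, that $g_j\ge ch$ for a fixed $c>0$, and that
$\Vol(g_j)\to\Vol(h)$. If $\Scal_{g_j}\ge\kappa$, then $\Scal_h\ge\kappa$.
\end{cor}

The closest earlier results are due to Mazurowski and Yao and concern dimension
three. They treat volume above distance below convergence in \cite{MY1}, and
uniformly bi-Lipschitz convergence in measure in \cite{MY2}, answering there a
question of Gromov \cite[Section 3.1.3]{Gr-Four}. Lee \cite{Lee} treats
convergence in measure in all dimensions when the bi-Lipschitz constants are close
to one. Corollary~\ref{cor-measure} answers Gromov's question in all dimensions
for every bi-Lipschitz constant, and Theorem~\ref{thm-main} does not assume that
any comparison maps are given.

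To prove Theorem~\ref{thm-main}, we observe that if $\Scal(p)<\kappa$, then a
harmonic oscillator centered at $p$ is strictly positive once $\kappa/4$ is added
to it. We complete the oscillator to a map with one pole and transplant it to
$M_j$, where positivity is forbidden by a degree obstruction
(Lemma~\ref{lem-osc}). The difficulty is that $M_j$ has a part of small volume
with uncontrolled geometry. We cut it off with a logarithmic cutoff, and we place
the pole at a point around which this part is sparse at every scale. The
obstruction is deduced in the Appendix from Gromov's cube inequality, which in high
dimensions we take from a recent preprint of Bi \cite{Bi}. We do not propose a
notion of scalar curvature at singular points. Theorem~\ref{thm-every} shows that
\eqref{test} cannot serve as one, even almost everywhere.

\section{Background}

\subsection{Review of intrinsic flat convergence}

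See \cite{AK,SW} for integral current spaces $(X,d,T)$, the mass measure $\|T\|$
and the intrinsic flat distance. Convergence in the $\VF$ sense means intrinsic
flat convergence together with convergence of total masses. We use two facts.

\begin{thm}[\cite{SW,AK,Por}]\label{thm-Z}
Suppose that $M_j^n$ converges to $(X,d,T)$ in the $\VF$ sense. Then all these
spaces have distance preserving embeddings into one complete separable metric space
$Z$, in which the volume measures $\vol_j$ converge weakly to $\|T\|$ and
\[
\int_{M_j}\varphi\,d\pi_1\wedge\dots\wedge d\pi_n\to T(\varphi,\pi_1,\dots,\pi_n)
\]
for all Lipschitz functions $\varphi,\pi_i$ on $Z$ with $\varphi$ bounded.
\end{thm}

\begin{thm}[{\cite[Appendix]{HLS}}]\label{thm-HLS}
Let $g_j$ be metrics on $\Sp^3$ with $C^{-1}g_0\le g_j\le Cg_0$, and suppose that
$d_{g_j}\to d$ uniformly. Then $(\Sp^3,g_j)$ converges to $(\Sp^3,d,[\Sp^3])$ in
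the Gromov--Hausdorff and intrinsic flat senses.
\end{thm}

\begin{defn}\label{def-regular}
A point $p$ of $(X,d,T)$ is regular if some ball about $p$ is isometric to a ball
in a smooth oriented Riemannian manifold $(M,h)$, and $T$ is given on this ball by
a positive integer $\theta$ times integration. We then put $\Scal(p)=\Scal_h(p)$.
\end{defn}

\subsection{Review of the cube inequality}

The weighted scalar curvature of a metric $g$ and a function $\psi$ is
\[
S(g,\psi)=\Scal_g-2\Delta\psi-|\nabla\psi|^2 .
\]

\begin{thm}[{\cite[Theorem 1.1 with $N=\infty$]{Bi}}]\label{thm-cube}
Let $(X^n,g)$ be a compact oriented Riemannian manifold and let
$F:(X,\partial X)\to([-1,1]^n,\partial[-1,1]^n)$ be continuous of nonzero degree.
Let $d_i$ be the distance between $\{F_i=-1\}$ and $\{F_i=1\}$. If
$S(g,\psi)\ge\sigma>0$ for some smooth $\psi$, then
$\sigma\le4\pi^2\sum_id_i^{-2}$.
\end{thm}

This inequality originates with Gromov \cite{Gr-Four}, and for $n\le7$ it needs
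only smooth $\mu$-bubbles. Bi's proof in all dimensions builds on \cite{BZ,OAI}.
In the Appendix we derive the following version, in which distances do not appear.

\begin{lem}\label{lem-osc}
Let $N^n$ be an oriented Riemannian manifold without boundary, not necessarily
complete or connected. Let $\Phi:N\to\R^n$ be a smooth proper map of nonzero
degree, and let $V$ be a continuous function with
$V\le|\Phi|^2-\sum_i|\nabla\Phi_i|$. Suppose that outside a compact set
\begin{equation}\label{ends}
|\nabla\Phi_i|\le\tfrac1{8n}|\Phi|^2\quad(1\le i\le n),\qquad
V\le\tfrac14|\Phi|^2 .
\end{equation}
Then there is no $\sigma>0$ such that
\begin{equation}\label{positive}
\int_N|\nabla\varphi|^2+\big(\tfrac14\Scal+V\big)\varphi^2\ \ge\
\sigma\int_N\varphi^2\qquad\text{for all }\varphi\in C_c^\infty(N).
\end{equation}
\end{lem}

Potentials of this shape are familiar from $\mu$-bubbles \cite{Gr-Four}, from
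Callias operators \cite{WXY} and from the descent data of \cite{Bi}.

\section{Threading the Sphere with Positive Scalar Curvature}

Fix $c\in(0,1)$. A \emph{weighted link} is a finite disjoint union $\Gamma$ of
great circles in $\Sp^3$ with a smooth function $a:\Gamma\to[c,1]$. Put $a=1$ off
$\Gamma$, and let $d_a(x,y)$ be the infimum of $\int a(\gamma)|\gamma'|_{g_0}$ over
Lipschitz curves $\gamma$ from $x$ to $y$.

\begin{prop}\label{prop-link}
For every weighted link there are smooth metrics $g_\alpha$ on $\Sp^3$ with
$c^2g_0\le g_\alpha\le C_cg_0$, where $C_c$ depends only on $c$, such that as
$\alpha\to0$:
\begin{enumerate}
\item $d_{g_\alpha}\to d_a$ uniformly and $\vol_{g_\alpha}\to\vol_0$ in total
variation;
\item $\liminf\,(\min\Scal_{g_\alpha})\ge6$;
\item $\liminf\MinA(g_\alpha)\ge4\pi$.
\end{enumerate}
\end{prop}

The metrics are a variant of the drawstrings of Kazaras and Xu \cite{KX1,KX2},
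which were inspired by \cite{LNN}. What is new is (3), whose right side does not
depend on the link. In this section $\alpha$ is small, and constants $C$ may depend
on the link but not on $\alpha$.

\subsection{The metrics and their scalar curvature}

Choose $r_0<1/10$ so that the tubes of radius $2r_0$ about the circles are
disjoint. In each tube
\[
g_0=g_\perp+g_\parallel,\qquad g_\perp=dr^2+\sin^2r\,d\theta^2,\qquad
g_\parallel=\cos^2r\,dt^2 .
\]
Fix a cutoff $\xi(r)$ equal to $1$ on $[0,r_0]$ and supported in $[0,2r_0)$. Fix a
smooth nondecreasing function $U$ equal to $0$ on $(-\infty,\frac14]$ and to $1$ on
$[\frac34,\infty)$, and define $\Lambda$ by $2\Lambda=1+(\log c)^2\max(U')^2$. Put
\begin{gather*}
\eps=e^{-1/\alpha},\qquad \ell=\sqrt{r^2+\eps^2},\qquad z=-\alpha\,\xi(r)\log\ell,\\
\psi=\Lambda(4z-z^2),\qquad u=U(z)\log a(t),\qquad \phi=\psi-u .
\end{gather*}
Define $g_\alpha=e^{2\phi}g_\perp+e^{2u}g_\parallel$ in the tubes and
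$g_\alpha=g_0$ elsewhere. This metric is smooth. We have $0\le z\le1$, with $z=1$
on $\Gamma$. Hence $0\le\psi\le3\Lambda$ and $\log a(t)\le u\le0$, which gives the
two-sided bound on $g_\alpha$. On compact subsets of $\Sp^3\setminus\Gamma$,
$g_\alpha\to g_0$ smoothly.

On $\{r\le r_0\}$ we have $z_r=-\alpha r/\ell^2$ and
$z_{rr}+z_r/r=-2\alpha\eps^2/\ell^4$. In particular
\begin{equation}\label{slow}
u_r\ge0,\qquad |\psi_r|+|u_r|+|\phi_r|\le C\alpha/\ell .
\end{equation}
The derivatives $u_t=-\phi_t$ and $u_{tt}$ are bounded, and they vanish where
$z\le\frac14$.

\begin{proof}[Proof of Proposition~\ref{prop-link}(2)]
It suffices to consider $r\le r_0$. The formula for the scalar curvature of a
diagonal metric gives
\[
\Scal=2e^{-2\phi}\big(3-\psi_{rr}-\psi_r\cot r-u_r^2+2u_r\tan r\big)
+\frac{2e^{-2u}}{\cos^2r}\big(2u_{tt}-5u_t^2\big).
\]
By the choice of $\Lambda$,
\[
-\psi_{rr}-\frac{\psi_r}r-u_r^2
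=\frac{2\Lambda(4-2z)\alpha\eps^2+\big(2\Lambda-(U')^2(\log a)^2\big)\alpha^2r^2}
{\ell^4}\ge\frac{\alpha^2}{\ell^2}.
\]
So the first bracket is at least $3-C\alpha+\alpha^2/\ell^2$. Fix
$\eta\in(0,\frac14)$. Where $z\le\eta$ we have $u=0$ and
$\Scal\ge e^{-8\Lambda\eta}(6-C\alpha)$. Where $z\ge\eta$ we have
$\ell\le e^{-\eta/\alpha}$, so $\Scal\to\infty$ uniformly. Let $\alpha\to0$ and
then $\eta\to0$.
\end{proof}

\subsection{Distances and volumes}

\begin{proof}[Proof of Proposition~\ref{prop-link}(1)]
The volume measures converge by dominated convergence. A Lipschitz curve $\gamma$
is tangent to $\Gamma$ at almost every time at which it lies on $\Gamma$. Thus
$|\gamma'|_{g_\alpha}\to a(\gamma)|\gamma'|_{g_0}$ almost everywhere, and
$\limsup d_{g_\alpha}\le d_a$.

For the other inequality put $a_s=1-(1-a(t))\min\{1,(2-r/s)_+\}$ for small $s$.
These functions are continuous on $\Sp^3$ and increase to $a$ as $s\downarrow0$.
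For fixed $s$ and small $\alpha$ we have $u=0$ on $\{r\ge s\}$, so
$g_\alpha\ge a_s^2g_0$. As $s\downarrow0$, minimizing curves for $a_s^2g_0$ between
two given points subconverge uniformly to a Lipschitz curve. By lower
semicontinuity of each $a_{s'}$-length and monotone convergence, its $a$-length is
at most the limit of their lengths. Hence $\liminf d_{g_\alpha}\ge d_a$. The
convergence is uniform because the distances are uniformly Lipschitz.
\end{proof}

\subsection{Minimal surfaces}

We show that in the limit the strings exert no force on a minimal surface.

\begin{proof}[Proof of Proposition~\ref{prop-link}(3)]
Let $\Sigma$ be a closed minimal surface for $g_\alpha$, with area $|\Sigma|$. In
the tubes let $e_1,e_2,e_3$ be the $g_\alpha$-unit vectors along
$\partial_r,\partial_\theta,\partial_t$, and let $\nu_i$ be the components of the
unit normal $\nu$ of $\Sigma$. For $0\le k(r)\le1$ and $r\le r_0$,
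\begin{align*}
e^{\phi}\dv_\Sigma(ke_1)={}&k'(1-\nu_1^2)+k(\cot r+\phi_r)(1-\nu_2^2)\\
&+k(u_r-\tan r)(1-\nu_3^2)+O(1).
\end{align*}
Take $k=r/\sqrt{r^2+s^2}$ and integrate $\dv_\Sigma(\xi ke_1)$ over $\Sigma$. By
\eqref{slow},
\[
\int_{\Sigma\cap\{r<r_0\}}k'(1-\nu_1^2)+\frac kr(1-\nu_2^2)\le C|\Sigma| .
\]
On $\{r<s\}$ both $k'$ and $k/r$ are at least $1/(3s)$, and $\nu_1^2+\nu_2^2\le1$.
This gives the first of the following estimates, for $s\le r_0$. Letting $s\to0$
gives the second, and a dyadic summation of the first gives the third.
\begin{equation}\label{tube}
|\Sigma\cap\{r<s\}|\le Cs|\Sigma|,\quad
\int_{\Sigma\cap\{r<r_0\}}\frac{1-\nu_2^2}{r}\le C|\Sigma|,\quad
\int_{\Sigma\cap\{r<r_0\}}\frac1\ell\le\frac C\alpha|\Sigma| .
\end{equation}

Let $X$ be a smooth vector field on $\Sp^3$. In the tubes write
$X=X^\perp+X^t\partial_t$ with $dt(X^\perp)=0$, and put $X^r=dr(X)$. Define
$X_\alpha=e^{-\psi}X^\perp+X^t\partial_t$ in the tubes and $X_\alpha=X$ elsewhere.
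On $\{r\le r_0\}$ the tensor $\frac12\mathcal L_{X_\alpha}g_\alpha$ differs by a
bounded tensor from
\[
\mathcal S=e^{-\psi}\big(X^r\phi_re^{2\phi}g_\perp+X^ru_re^{2u}g_\parallel
-\psi_re^{2\phi}\,dr\odot g_\perp(X^\perp,\cdot)\big),
\]
where $\odot$ is the symmetric product with $dr\odot dr=dr^2$. We have
$|\mathcal S|\le C\alpha/\ell$, and
\[
\mathcal S(e_1,e_1)+\mathcal S(e_3,e_3)=e^{-\psi}X^r(\phi_r+u_r-\psi_r)=0 .
\]
Therefore
$|\tr_\Sigma\mathcal S|=|\mathcal S(e_2,e_2)-\mathcal S(\nu,\nu)|
\le C\alpha\ell^{-1}(1-\nu_2^2)^{1/2}$. By \eqref{tube} and Cauchy--Schwarz,
\begin{equation}\label{noforce}
\int_{\Sigma\cap\{r<s\}}|\dv_\Sigma X_\alpha|\le C(s+\sqrt\alpha)|\Sigma| .
\end{equation}

Now let $\Sigma_\alpha$ be closed minimal surfaces of bounded area, with
$\alpha\to0$. A subsequence converges to a varifold $\mathbf V$. By \eqref{tube},
$\mathbf V$ has no mass on $\Gamma$, and its total mass for $g_0$ is
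$\lim|\Sigma_\alpha|$. Since $X_\alpha\to X$ smoothly away from $\Gamma$,
\eqref{noforce} shows that $\mathbf V$ is stationary in the round sphere.

The tori $\{r=s\}$, $s\le r_0$, have mean curvature
$e^{-\phi}(\psi_r+\cot r-\tan r)>0$. By the maximum principle, $\Sigma_\alpha$
contains a point at distance at least $r_0$ from $\Gamma$. The monotonicity formula
\cite{Sim} shows that $\mathbf V$ has density at least $1$ at a limit of these
points. The cone over $\mathbf V$ is stationary in $\R^4$, so by upper
semicontinuity its density at the vertex is at least $1$. That density is the mass
of $\mathbf V$ divided by $4\pi$. Hence $\lim|\Sigma_\alpha|\ge4\pi$.
\end{proof}

\section{Threaded Spheres and their Limit Spaces}

\begin{lem}\label{lem-diag}
Let $(\Gamma_j,a_j)$ be weighted links with the same $c$, and suppose that
$d_{a_j}\to d$ pointwise. Then there are metrics $g_j$ satisfying \eqref{bounds}
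such that $d_{g_j}\to d$ uniformly, $\vol_{g_j}\to\vol_0$ in total variation, and
$(\Sp^3,g_j)$ converges to $(\Sp^3,d,[\Sp^3])$ in the Gromov--Hausdorff and
intrinsic flat senses.
\end{lem}

\begin{proof}
Since $d_{a_j}\le d_0$, the convergence $d_{a_j}\to d$ is uniform. Apply
Proposition~\ref{prop-link} to each link with a sufficiently small $\alpha$, and
rescale by factors tending to $1$ to get $\Scal\ge6$. Then apply
Theorem~\ref{thm-HLS}.
\end{proof}

The great circles that meet a given one form a closed nowhere dense set. So we can
fix pairwise disjoint great circles $\gamma_1,\gamma_2,\dots$, parametrized by
arclength, that are dense in the space of great circles.

\subsection{The proof of Theorem~\ref{thm-smooth}}

Choose $c$ with $c^2g_0\le h$. Let $\Gamma_j=\gamma_1\cup\dots\cup\gamma_j$, with
weight $a_j=|\gamma_i'|_h$ on $\gamma_i$. The $a_j$-length of a curve is at least
its $h$-length, so $d_{a_j}\ge d_h$. Conversely, $d_h(x,y)$ is approximated by
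$h$-lengths of polygons made of arcs of great circles. Each such arc is
approximated in $C^1$ by an arc of some $\gamma_i$, and the gaps can be closed by
curves of small $g_0$-length. Hence $d_{a_j}\to d_h$, and Lemma~\ref{lem-diag}
applies. \qed

\subsection{The proof of Theorem~\ref{thm-every}}

Divide the sequence $(\gamma_k)$ into consecutive finite blocks, numbered
$i=1,2,\dots$, so that every great circle is within Hausdorff distance $4^{-i}/16$
of a circle in block $i$. Give the circles in block $i$ the constant weight
$1-2^{-i}$. Let $d_i$ be the distance defined by the first $i$ blocks. These
distances decrease to a limit $d$, and
\begin{equation}\label{sandwich}
(1-2^{-i-1})\,d_i\le d\le d_i\qquad(i\ge0).
\end{equation}
As a uniform limit of length metrics on a compact space, $d$ is geodesic.

Each $d_i$ is bi-Lipschitz to $d_0$ and agrees with it locally off finitely many
circles. So its Hausdorff measure $\mathcal H^3$ and the mass measure of $[\Sp^3]$
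both equal $\vol_0$. By \eqref{sandwich} the same is true for $d$. Thus the
sequence given by Lemma~\ref{lem-diag} also converges in the metric measure and
$\VF$ senses.

Let $0<\delta=d_0(x,y)\le1$, and choose $i\ge1$ with $2^{-i}\le\delta\le2^{1-i}$.
Travelling along a circle of block $i$ close to a great circle through $x$ and $y$
gives
\[
d(x,y)\le(1-2^{-i})\delta+\tfrac14\,4^{-i}\le\delta-\tfrac14\delta^2 .
\]
So for small $r$, the $d$-ball of radius $r$ about any point $p$ contains the round
ball of radius $r+r^2/4$. Its measure is at least
$\frac43\pi r^3(1+\frac34r-Cr^2)$, and $Q(p,r)\le C-\frac3{4r}$. \qed

\section{Scalar Curvature at Regular Points of Volume Preserving Limits}

Let $B\subset\R^n$ be the open ball of radius $R$ about $0$. Let $h$ be a smooth
metric near $\bar B$ for which the standard coordinates $y$ are normal coordinates
at $0$. Fix $L\ge\max\{1,R\}$.

\begin{defn}
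Let $(N^n,g)$ be an oriented Riemannian manifold without boundary. An $L$-chart is
a pair of smooth maps $f:N\to\R^n$ and $\chi:N\to[0,1]$, where $\chi$ has compact
support and $|f|,|df|,|d\chi|\le L$. Put
\[
W=\{\chi\ge\tfrac12\}\cap f^{-1}(\bar B).
\]
Given $0<\delta\le\frac12$, a point of $W$ is good if $\chi=1$ near it and if
$\det df>0$ and $|f^*h-g|_g<\delta$ at it. We write $G$ for the set of good points,
and $E$ for the compact set $W\setminus G$.
\end{defn}

Here $f^*(dy^1\wedge\dots\wedge dy^n)=\det df\cdot\vol_g$. Despite the name, $f$
need not be injective. Theorem~\ref{thm-main} and Corollary~\ref{cor-measure} both
follow from the next statement.

\begin{prop}\label{prop-local}
Suppose that $(N_j,g_j)$ have $\Scal\ge\kappa$ and carry $L$-charts $(f_j,\chi_j)$
such that
\begin{enumerate}
\item[(a)] $\Vol(E_j)\to0$ for every $\delta$;
\item[(b)] $\sup_j\Vol(W_j)<\infty$, and
$\liminf_j\Vol(W_j\cap f_j^{-1}(O))>0$ for every open ball $O\subset B$.
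\end{enumerate}
Then $\Scal_h(0)\ge\kappa$.
\end{prop}

Fix a smooth function $\gamma:[0,1]\to[0,1]$ that vanishes on $[0,\frac12]$ and has
$\gamma(1)=1$.

\subsection{A harmonic oscillator on the limit}

For a map $\Phi$ to $\R^n$ and a vector field $X$, put
\[
I(\Phi,X)=\frac\kappa4+|\Phi|^2-\sum_i|\nabla\Phi_i|+\dv X-|X|^2 .
\]
The role of $X$ comes from expanding $\int|\nabla\varphi+\varphi X|^2\ge0$, which
gives
\begin{equation}\label{square}
\int|\nabla\varphi|^2\ge\int(\dv X-|X|^2)\varphi^2
\qquad(\varphi\in C_c^\infty).
\end{equation}

\begin{lem}\label{lem-model}
Suppose that $\Scal_h(0)<\kappa$. There are an open ball $B'\subset\frac12B$ and a
constant $C_0$ with the following property. For every large $\lambda$ there are
$\sigma\in(0,1)$, a smooth vector field $X_0$ supported in $\frac12B\setminus B'$,
and smooth maps $\Phi^q:\R^n\setminus\{q\}\to\R^n$, $q\in B'$, such that
\begin{enumerate}
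\item $\Phi^q=\lambda e_1/|y-q|$ outside $\frac12B$, and
$\Phi^q=\lambda A(y-q)/|y-q|^2$ near $q$, where $A$ is a reflection;
\item $|\Phi^q|\le C_0\lambda|y-q|^{-1}$ and $|d\Phi^q|\le C_0\lambda|y-q|^{-2}$;
\item $I(\Phi^q,X_0)\ge\sigma|y-q|^{-2}$ on $\bar B\setminus\{q\}$, computed with
$h$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $q_0\in\frac12B\setminus\{0\}$. By Hopf's degree theorem there is a smooth map
$\Omega:\R^n\setminus\{0,q_0\}\to\Sp^{n-1}$ that equals $y/|y|$ near $0$,
$A(y-q_0)/|y-q_0|$ near $q_0$, and $e_1$ outside $\frac12B$. Let $\xi_0$ and
$\xi_1$ be cutoffs with small disjoint supports, equal to $1$ near $0$ and near
$q_0$ respectively. For $q$ in a very small ball $B'$ about $q_0$, put
\[
\Phi^q(y)=\lambda\Big(\xi_0|y|+\frac{1-\xi_0}{|y-q|}\Big)\,
\Omega\big(y-\xi_1(y)(q-q_0)\big).
\]
Then (1) and (2) hold, and $\Phi^q=\lambda y$ near $0$. Outside any fixed ball
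about $0$ we have $|\Phi^q|\ge c\lambda/|y-q|$, with $c>0$ depending on the ball.
So there, for large $\lambda$,
\begin{equation}\label{outer}
I(\Phi^q,0)\ge\tfrac12c^2\lambda^2|y-q|^{-2}.
\end{equation}

Write $\Ric$ and $\Scal$ for the curvatures of $h$ at $0$. In normal coordinates
$h_{ik}y^k=y^i$, and
\[
\sum_i|\nabla y^i|=n+\tfrac16\Ric(y,y)+O(|y|^3),\qquad
\log\sqrt{\det h}=-\tfrac16\Ric(y,y)+O(|y|^3).
\]
Define $m>0$ by $2nm=\frac14(\kappa-\Scal)$, and let
$X_1=\big((\lambda-m)y^i-\frac14\Ric_{ik}y^k\big)\partial_i$. Then
\begin{align*}
\dv X_1&=n(\lambda-m)-\tfrac14\Scal-\tfrac\lambda3\Ric(y,y)
+O(|y|^2+\lambda|y|^3),\\
|X_1|^2&=(\lambda-m)^2|y|^2-\tfrac\lambda2\Ric(y,y)+O(|y|^2).
\end{align*}
The terms $\lambda\Ric(y,y)$ cancel in $I$, since $-\frac16-\frac13+\frac12=0$.
Thus
\[
I(\lambda y,X_1)=nm+2\lambda m|y|^2+O(|y|^2+\lambda|y|^3)\ge nm+\lambda m|y|^2
\]
for large $\lambda$, on a ball $|y|\le r_1$ that does not depend on $\lambda$.
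Decrease $r_1$ so that $\xi_0=1$ and $\Phi^q=\lambda y$ on this ball.

Let $0\le\zeta\le1$ be smooth, equal to $0$ for $|y|\le r_1/2$ and to $1$ for
$|y|\ge r_1$, and put $X_0=(1-\zeta^2)X_1$. On the annulus between these radii,
\begin{align*}
I(\Phi^q,X_0)&\ge(1-\zeta^2)I(\Phi^q,X_1)+\zeta^2I(\Phi^q,0)-C\lambda\zeta\\
&\ge c'\lambda(1-\zeta^2)+c'\lambda^2\zeta^2-C\lambda\zeta\ \ge\ c'\lambda-C',
\end{align*}
with constants independent of $\lambda$. Together with \eqref{outer}, this proves
(3).
\end{proof}

\subsection{Cutting off the uncontrolled region}

Fix an $L$-chart. In this subsection constants depend only on $n$, $L$, $B$ and
$h$. The first lemma is a substitute for the Sobolev inequality, which may fail on
$N$.

\begin{lem}\label{lem-sob}
For $\psi\in C_c^\infty(N)$,
\[
\Big|\int\psi\det df\Big|\le C\,|f(\supp\psi)|^{1/n}\int|\nabla\psi| .
\]
\end{lem}

\begin{proof}
Let $k\in C_c^\infty(\R^n)$ satisfy $0\le k\le1$ and $k=1$ on $f(\supp\psi)$. The
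gradient $Y$ of its Newtonian potential has $\dv Y=k$ and
$|Y|\le C(\int k)^{1/n}$. With $dy$ the Euclidean volume form,
\[
\int\psi\det df=\int\psi\,d\big(f^*\iota_Ydy\big)
=-\int d\psi\wedge f^*\iota_Ydy .
\]
Now let $\int k$ decrease to $|f(\supp\psi)|$.
\end{proof}

Given $q\in\frac12B\setminus f(E)$, put
\[
\varrho=\chi|f-q|,\qquad N'=\{\varrho>0\},\qquad P=W\cap f^{-1}(q),\qquad
\En(\varphi)=\int_{N'}|\nabla\varphi|^2+\varrho^{-2}\varphi^2 .
\]
Then $P$ is a finite set of good points, and the sets $\{\varrho\ge s\}$, $s>0$,
are compact. Also $\varrho\le2L$ and $|\nabla\varrho|\le L_1:=3L^2$.

\begin{lem}\label{lem-cut}
For every $\eta>0$ there is $\eps>0$, depending only on $\eta,n,L,B,h$, with the
following property. Suppose that
\begin{equation}\label{sparse}
\Vol(E\cap\{\varrho<s\})\le\eps s^n\qquad\text{for all }s>0 .
\end{equation}
Then there is a smooth function $\beta:N'\to[0,1]$, vanishing where
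$\chi\le\frac12$ and equal to $1$ near $P$, such that
\[
\int_D\big(|\nabla\beta|^2+\varrho^{-2}\big)\varphi^2\le\eta\,\En(\varphi)
\qquad\text{for all }\varphi\in C_c^\infty(N'),
\]
where $D$ is the set of $x\in W\cap N'$ such that $|f(x)|\le R/2$, $\beta(x)>0$,
and either $x\in E$ or $\beta(x)<1$.
\end{lem}

\begin{proof}
\emph{A potential.} Since $E$ is a compact subset of $N'$, we can choose
$e\in C_c^\infty(N')$ with $0\le e\le1$, $e=1$ on $E$, and
$\int_{\{\varrho<s\}}e\le2\eps s^n$ for all $s$. Let $\Lambda=2n^2L_1^2$. Solve
\begin{equation}\label{potential}
-\Delta v+\Lambda\varrho^{-2}v=\Lambda\varrho^{-2}e
\end{equation}
with zero boundary values on an exhaustion of $N'$ by smooth compact domains. The
solutions $v_k$ increase to a smooth solution $v$ on $N'$ with $0\le v\le1$. Near
$P$ we have $e=0$ and $\Delta\varrho^2=\Delta|f-q|^2\le2nL^2+o(1)<\Lambda$. So
multiples of $\varrho^2$ are supersolutions there, and $v\to0$ at $P$ by the
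maximum principle.

For $s>0$ let $\omega=\min\{\varrho/s,s/\varrho\}^n$, so that
$|\nabla\omega|^2\le\frac12\Lambda\varrho^{-2}\omega^2$. Multiply the equation for
$v_k$ by $\omega^2v_k$, and use
$\nabla v_k\cdot\nabla(\omega^2v_k)\ge-|\nabla\omega|^2v_k^2$. In the limit we get
\begin{equation}\label{agmon}
\int\varrho^{-2}\omega^2v^2\le2\int\varrho^{-2}\omega^2e\le C\eps s^{n-2},
\end{equation}
where the last step is a sum over dyadic ranges of $\varrho$.

Fix $t\in(0,\frac12)$ and put $\tilde v=v+t^5$. This is a positive supersolution of
\eqref{potential}. Multiplying by $\varphi^2/\tilde v$ and integrating gives
\[
\int\Big(|\nabla\log\tilde v|^2+\Lambda\varrho^{-2}\frac e{\tilde v}\Big)\varphi^2
\le\int2\varphi\nabla\varphi\cdot\nabla\log\tilde v+\Lambda\varrho^{-2}\varphi^2 .
\]
Hence
\begin{equation}\label{hardy}
\int|\nabla\log\tilde v|^2\varphi^2\le C\En(\varphi),\qquad
\int_{E\cap\{\tilde v\le t\}}\varrho^{-2}\varphi^2\le Ct\,\En(\varphi).
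\end{equation}

\emph{The cutoff.} Let $w$ and $\zeta$ be fixed smooth $[0,1]$-valued functions of
$\log\tilde v/\log t$, chosen as follows. We have $w=1$ where $\tilde v\le t^3$ and
$w=0$ where $\tilde v\ge t^2$. We have $\zeta=1$ where $t^3\le\tilde v\le t^2$, and
$\zeta$ is supported where $t^4\le\tilde v\le t$. Put $\beta=\gamma(\chi)w$, which
equals $1$ near $P$. Then
\[
|\nabla\beta|\le C|\log t|^{-1}|\nabla\log\tilde v|+C\varrho^{-1}.
\]
Moreover $D\subset(E\cap\{\tilde v\le t\})\cup D'$, where
$D'=G\cap\{|f|\le R/2\}\cap\{\zeta=1\}$. In view of \eqref{hardy}, it remains to
estimate $\int_{D'}\varrho^{-2}\varphi^2$.

\emph{The transition region.} Let $\xi\in C_c^\infty(B)$ be a cutoff equal to $1$
on $\frac12\bar B$. Let $\vartheta$ be a cutoff equal to $1$ on $[1,2]$ and
supported in $[\frac12,4]$. For $s\in2^{\mathbb Z}$ put
\[
\psi_s=\gamma(\chi)\,\xi(f)\,\zeta\,\vartheta(\varrho/s)\,\varphi^2 .
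\]
Its support lies in
$W\cap\{v\ge t^4/2\}\cap\{\tilde v\le t\}\cap\{s/2\le\varrho\le4s\}$. By
\eqref{agmon} the support has volume at most $Ct^{-8}\eps s^n$, and hence so does
its image under $f$. Now $\det df\ge1/C$ on $G$ and $\det df\ge-C$ on $E$. So
Lemma~\ref{lem-sob} gives
\[
\int_G\psi_s\le C\int_E\psi_s+C(t^{-8}\eps)^{1/n}s\int|\nabla\psi_s| .
\]
On the support of $\psi_s$ we have
$|\nabla\psi_s|\le2|\varphi||\nabla\varphi|
+C(\varrho^{-1}+|\nabla\log\tilde v|)\varphi^2$. Divide by $s^2$, sum over $s$, and
use Cauchy--Schwarz and \eqref{hardy}. The result is
\[
\int_{D'}\varrho^{-2}\varphi^2\le C\big(t+(t^{-8}\eps)^{1/n}\big)\En(\varphi).
\]
The integral in the statement is therefore at most
$C\big(|\log t|^{-2}+t+(t^{-8}\eps)^{1/n}\big)\En(\varphi)$. Choose $t$ small, and
then $\eps$ small.
\end{proof}

\subsection{The proof of Proposition~\ref{prop-local}}

Suppose that $\Scal_h(0)<\kappa$. We apply Lemma~\ref{lem-model} with a large
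$\lambda$, depending only on $h,\kappa,n,L,B$. We then choose $\delta$, $\eta$ and
$j$, in this order. Constants $C$ may depend on $\lambda$, but not on $\delta$,
$\eta$, $j$ or $q$. Let $\eps$ be given by Lemma~\ref{lem-cut}.

\emph{Choice of the pole.} Apply Lemma~\ref{lem-sob} to $\gamma(\chi_j)\xi(f_j)$,
where $\xi$ is a fixed bump function supported in $B'$. By (a) and (b),
$\liminf|f_j(W_j)\cap B'|>0$. On the other hand $|f_j(E_j)|\le L^n\Vol(E_j)\to0$.
Also $|f_j-q|\le2\varrho$ on $W_j$. So the Hardy--Littlewood maximal inequality,
applied to the push-forward of the volume measure of $E_j$, shows that
\eqref{sparse} fails only for $q$ in a set of measure at most
$C\Vol(E_j)/\eps\to0$. Hence for large $j$ there is a point
\[
q\in\big(f_j(W_j)\cap B'\big)\setminus f_j(E_j)
\]
satisfying \eqref{sparse}. Fix such $j$ and $q$, and drop the index $j$. Note that
$P\neq\emptyset$.

\emph{Transplanting the oscillator.} Take $\beta$ from Lemma~\ref{lem-cut}, and
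define on $N'$
\[
\Phi=\frac{\lambda e_1}{\varrho}
+\beta\Big(\Phi^q(f)-\frac{\lambda e_1}{|f-q|}\Big),\qquad X=\beta X_f,
\qquad\text{where }\ \iota_{X_f}\vol_g=f^*(\iota_{X_0}\vol_h).
\]
Then $|X_f|\le C$ and $\dv X_f=J\cdot(\dv_hX_0)\circ f$, where
$f^*\vol_h=J\vol_g$. Every point of $N'$ is of one of three types.

(i) The point is not in $W$, or it has $|f|>R/2$ or $\beta=0$. There
$\Phi=\lambda e_1/\varrho$ and $X=0$ to first order. (Recall that $\nabla\beta=0$
wherever $\beta$ is $0$ or $1$.) So
$I(\Phi,X)\ge\kappa/4+(\lambda^2-\lambda L_1)\varrho^{-2}\ge\varrho^{-2}$.

(ii) The point is good and $\beta=1$. There $\Phi=\Phi^q\circ f$ and $X=X_f$ to
first order, and $df$ is within $C\delta$ of an orientation preserving isometry. By
Lemma~\ref{lem-model},
$I(\Phi,X)\ge(\sigma-C\delta)\varrho^{-2}\ge\frac12\sigma\varrho^{-2}$, once
$\delta$ is fixed small enough.

(iii) The point is in $D$. There $I(\Phi,X)\ge-C(\varrho^{-2}+|\nabla\beta|^2)$.

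In all three cases $|\dv X|+|X|^2\le C(\varrho^{-2}+1_D|\nabla\beta|^2)$. Put
$V=|\Phi|^2-\sum|\nabla\Phi_i|$. Then for some $b\in(0,\sigma/4)$, independent of
$\eta$ and $j$,
\begin{equation}\label{pointwise}
\frac\kappa4+V+(1-b)(\dv X-|X|^2)\ \ge\
b\varrho^{-2}-C\,1_D\big(\varrho^{-2}+|\nabla\beta|^2\big).
\end{equation}

\emph{The ends of $N'$.} If $\varrho_0$ is small enough, a point with
$\varrho\le\varrho_0$ is either close to $P$, where
$\Phi=\lambda A(f-q)/|f-q|^2$, or outside $W$, where $\Phi=\lambda e_1/\varrho$. In
both cases $X=0$, $|\Phi|=\lambda/\varrho$ and
$|\nabla\Phi_i|\le L_1\lambda\varrho^{-2}\le|\Phi|^2/(8n)$. In particular $\Phi$ is
proper. A value far out on the negative $e_1$-axis has exactly one preimage near
each point of $P$, and no others. All of them have the same sign, because $f$
preserves orientation at good points. So $\deg\Phi\ne0$.

On $\{\varrho\le\varrho_0\}$ we have $V\ge\frac14|\Phi|^2$ and
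$\frac14(\kappa+|\Phi|^2)\ge\varrho^{-2}$. We may therefore lower $V$ continuously,
keeping \eqref{pointwise}, so that $V=\frac14|\Phi|^2$ on
$\{\varrho\le\varrho_0/2\}$. The hypotheses of Lemma~\ref{lem-osc} now hold on $N'$.

But $\Scal\ge\kappa$, \eqref{square}, \eqref{pointwise} and Lemma~\ref{lem-cut}
give
\[
\int|\nabla\varphi|^2+\big(\tfrac14\Scal+V\big)\varphi^2\ge(b-C\eta)\En(\varphi)
\ge\frac b{8L^2}\int\varphi^2
\]
for all $\varphi\in C_c^\infty(N')$, if $\eta=b/(2C)$. This contradicts
Lemma~\ref{lem-osc}. \qed

\subsection{The proof of Theorem~\ref{thm-main}}

Let $Z$ be as in Theorem~\ref{thm-Z}. Near $p$, identify $M_\infty$ with $(M,h)$,
so that $\|T\|=\theta\vol_h$ there. We build $L$-charts from distance functions.

Let $v_a\in T_pM$, $1\le a\le n(n+1)/2$, be unit vectors along the edges of a
regular simplex, numbered so that $v_1,\dots,v_n$ is a basis. The tensors
$v_a\otimes v_a$ form a basis of the symmetric tensors, and their sum is a multiple
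of the identity. For a small fixed $s>0$ put $u_a=d_Z(\cdot,\exp_p(-sv_a))$. These
functions are $1$-Lipschitz on $Z$. On $M$ they are smooth near $p$, with unit
gradients equal to $v_a$ at $p$. So near $p$ in $M$ there are smooth functions
$c_a>0$ with
\[
h=\sum_ac_a\,du_a^2,\qquad\sum_ac_a=n .
\]
The map $u=(u_1,\dots,u_n)$ restricts to a chart of $M$ at $p$. For small $R$,
$F=(u|_M)^{-1}\circ u$ is a Lipschitz map from $B_Z(p,5R)$ to $M$ that fixes the
points of $M$.

For increasing $n$-tuples $I$ put $c_I=\prod_{a\in I}c_a$. Write
$du_I=m_I\vol_h$ on $M$ and $du_I=m_I^j\vol_j$ on $M_j$. On $M_j$, evaluate $c_a$
and $m_I$ at $F$, and put $k_j=\sum c_a\,du_a^2$. By the Cauchy--Binet formula,
$\sum c_Im_I^2=1$ and $\sum c_I(m_I^j)^2=\det k_j$. Also $\tr k_j\le n$. Hence,
almost everywhere,
\begin{equation}\label{calib}
\sum_Ic_Im_Im_I^j\le(\det k_j)^{1/2}\le(\tr k_j/n)^{n/2}\le1 .
\end{equation}
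Let $\varphi\ge0$ be Lipschitz and supported in $B_Z(p,5R)$. By
Theorem~\ref{thm-Z},
\[
\int_{M_j}\varphi\sum_Ic_Im_Im_I^j\,\vol_j\ \to\ \theta\int_M\varphi\,\vol_h
=\lim_{j\to\infty}\int_{M_j}\varphi\,\vol_j .
\]
So on $M_j\cap B_Z(p,4R)$, all the gaps in \eqref{calib} tend to zero in
$\vol_j$-measure. It follows that $k_j-g_j\to0$ and $m_I^j-m_I\to0$ in measure.

Cramer's rule expresses each $du_a$ in terms of $du_1,\dots,du_n$ through ratios of
these minors, and $m_{(1,\dots,n)}$ is bounded away from zero. Since
$F^*(du_i|_M)=du_i$ for $i\le n$, we get $du_a-F^*(du_a|_M)\to0$ in measure for
every $a$. Therefore $F^*h-g_j\to0$ in measure. The Jacobian
$m^j_{(1,\dots,n)}/m_{(1,\dots,n)}$ of $F$ tends to $1$ in measure.

Let $f$ be $F$ written in oriented normal coordinates at $p$, and extend it from
$B_Z(p,4R)$ to a bounded Lipschitz map $Z\to\R^n$. Choose smooth maps $f_j$ on $M_j$
with uniformly bounded differentials, $|f_j-f|\le1/j$ and
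$\int|df_j-df|\le1/j$. Choose smooth cutoffs $\chi_j$ with $|d\chi_j|\le2/R$, equal
to $1$ on $B_Z(p,2R)$ and supported in $B_Z(p,3R)$. These are $L$-charts for a
fixed $L$.

The closed set $\{2R\le d_Z(\cdot,p)\le3R,\ |f|\le3R/2\}$ has $\|T\|$-measure zero,
so its $\vol_j$-measure tends to zero. With the convergence in measure just proved,
this gives (a). The weak convergence $\vol_j\to\|T\|$ gives (b).
Proposition~\ref{prop-local} now yields $\Scal(p)\ge\kappa$. \qed

\subsection{The proof of Corollary~\ref{cor-measure}}

Let $N_j$ be a normal coordinate ball of $h$ of radius $4R$ about a given point,
equipped with $g_j$. Let $f_j$ be the coordinate map, and let $\chi_j$ be a fixed
cutoff equal to $1$ on $2B$. Since $g_j\ge ch$, these are $L$-charts for a fixed
$L$, and (b) holds. By convergence in measure, the set where
$|h-g_j|_{g_j}<\delta$ has $g_j$-volume at least $\Vol(h)-o(1)$. Since
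$\Vol(g_j)\to\Vol(h)$, this gives (a). \qed

\section{Appendix: From the Cube Inequality to Lemma~\ref{lem-osc}}

\subsection{Outline of the proof}

Suppose that \eqref{positive} holds with some $\sigma>0$. In Step 1 we turn it into
a pointwise inequality for a weighted scalar curvature. In Steps 2 and 3 we replace
the metric by that of a graph. This converts one term $\Phi_i^2-|\nabla\Phi_i|$
into curvature and makes the $i$th direction very long. In Step 4 we do this $n$
times and contradict Theorem~\ref{thm-cube}. The graph solves a weighted form of
the regularized Jang equation, and its curvature is computed as by Schoen and Yau
\cite{SY}.

\subsection{Step 1: a pointwise inequality}

Write $\bar g$ for the given metric. For large $\Theta$ put
\[
K=\Phi^{-1}([-2\Theta,2\Theta]^n),\qquad
V_i=\big(1-\Theta^{-2}|\nabla\Phi_i|\big)\Phi_i^2-|\nabla\Phi_i| ,
\]
with norms taken in $\bar g$. At points of $K$ where \eqref{ends} holds, we have
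$|\nabla\Phi_i|\le\Theta^2/2$ and $\sum V_i\ge(\frac12-\frac18)|\Phi|^2\ge V$. On
the remaining fixed compact set, $V_i\to\Phi_i^2-|\nabla\Phi_i|$ uniformly as
$\Theta\to\infty$. So we can fix $\Theta$ with $|\nabla\Phi_i|\le\Theta^2$ and
$\sum V_i\ge V-\sigma/4$ on $K$.

Choose a smooth function $\tilde V$ with $V\le\tilde V\le V+\sigma/4$, and a
relatively compact smooth open set containing $K$. On each of its components let
$\varphi>0$ be a first Dirichlet eigenfunction of
$-\Delta+\frac14\Scal+\tilde V$. With $\bar\psi=2\log\varphi$ we have
$S(\bar g,\bar\psi)=\Scal-4\Delta\varphi/\varphi$. So by \eqref{positive},
\begin{equation}\label{start}
S(\bar g,\bar\psi)+4\sum_iV_i\ge2\sigma\qquad\text{on }K .
\end{equation}
Double a smaller compact smooth neighborhood of $K$, and extend $\bar g$,
$\bar\psi$ and $\Phi$ smoothly from one half. From now on we work on the resulting
closed manifold $\hat N$.

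For $a>0$ let $\omega_a:\R\to\R$ solve
\[
\omega_a'=1+\frac{\omega_a^2}{\Theta^2(1+a\omega_a^2)},\qquad\omega_a(0)=0 .
\]
It is odd and increasing, and $|\omega_a(x)|\ge|x|$. As $a\to0$ it tends to
$\Theta\tan(x/\Theta)$ on $|x|<\pi\Theta/2$, so $\omega_a(\pi\Theta/2)\to\infty$.
Since $\omega_a'\le1+\omega_a^2/\Theta^2$, for every $a$ and every metric
$g\ge\bar g$ the function $\mu=2\omega_a(\Phi_i)$ satisfies
\begin{equation}\label{mu}
\mu^2-2|\nabla\mu|_g\ge4V_i\qquad\text{on }K .
\end{equation}

\subsection{Step 2: a graph and its curvature}

Let $g$, $\psi$ and $\mu$ be a metric and two functions on $\hat N$, all smooth,
and let $\eps>0$. Consider the equation
\begin{equation}\label{jang}
\mathcal M\tau+\eps\tau=\mu,\qquad
\mathcal M\tau=-e^{-\psi}\dv\frac{e^\psi\nabla\tau}{\sqrt{1+|\nabla\tau|^2}} .
\end{equation}
The graph of $\tau$ in $\hat N\times\R$ has induced metric $g'=g+d\tau^2$. Let
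$\nu$ be its upward unit normal, $A$ its second fundamental form and $H=\dv\nu$.
Put $u=\langle\nu,\partial_t\rangle=(1+|\nabla\tau|^2)^{-1/2}$. Then
$\mathcal M\tau=H+\nu(\psi)$.

Vertical translations preserve $H+\nu(\psi)$, and on the graph this function equals
$\mu-\eps t$. The variation formula for the weighted mean curvature therefore gives
\begin{equation}\label{jacobi}
-\Delta'_\psi u-\big(|A|^2+\Ric(\nu,\nu)-\nabla^2\psi(\nu,\nu)\big)u
=-\partial_t^{\top}(\mu-\eps t)=u\,\nu(\mu)+\eps(1-u^2).
\end{equation}
Here $\Delta'_\psi=\Delta_{g'}+\langle\nabla\psi,\nabla\,\cdot\,\rangle_{g'}$, and
$\partial_t^\top=\partial_t-u\nu$.

The maximum principle gives $|\eps\tau|\le\max|\mu|$. At a minimum of $u$,
\eqref{jacobi} gives $\eps(1-u^2)\le Cu$, which bounds $|\nabla\tau|$. With these
estimates \eqref{jang} is uniformly elliptic, and its linearization is invertible
because $\eps>0$. So the continuity method, with $\mu$ replaced by $s\mu$ for
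$s\in[0,1]$, produces a smooth solution.

The Gauss equation and the identity
$\Delta_g\psi=\Delta_{g'}\psi+H\nu(\psi)+\nabla^2\psi(\nu,\nu)$ give
\[
2\big(|A|^2+\Ric(\nu,\nu)-\nabla^2\psi(\nu,\nu)\big)
=|A|^2+S(g,\psi)-S(g',\psi)+(\mathcal M\tau)^2 .
\]
For $\psi'=\psi+\log u$ we have
$S(g',\psi')=S(g',\psi)-2u^{-1}\Delta'_\psi u+|\nabla\log u|_{g'}^2$. Combining
these two identities with \eqref{jacobi}, we obtain
\begin{equation}\label{gain}
S(g',\psi')\ge S(g,\psi)+(\mu-\eps\tau)^2-2|\nabla\mu|_g .
\end{equation}

\subsection{Step 3: stretching one direction}

Fix $T>0$, an index $i$, a metric $g\ge\bar g$ and a weight $\psi$. Let
$K_i^\pm=K\cap\{\Phi_i=\pm2\Theta\}$. We claim that there are $\tau$ and $\psi'$
such that, with $g'=g+d\tau^2$,
\begin{equation}\label{stretch}
\pm\tau>T\ \text{ on }K_i^\pm,\qquad
S(g',\psi')\ge S(g,\psi)+4V_i-\frac\sigma n\ \text{ on }K\cap\{|\tau|\le T\}.
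\end{equation}

Choose $r$ below the injectivity radius of $g$, and so small that
$\pm\Phi_i\ge\pi\Theta/2$ on $B_g(x,r)$ for all $x\in K_i^\pm$. On such a ball let
$d=d_g(x,\cdot)$ and $\beta=\sqrt{r^2-d^2}$. Then
$\mathcal M\beta=r^{-1}e^{-\psi}\dv(e^\psi d\,\nabla d)\le C_1$, where $C_1$ depends
only on $g$, $\psi$ and $r$. Choose $a$ with $2\omega_a(\pi\Theta/2)\ge C_1+1$, and
solve \eqref{jang} with $\mu=2\omega_a(\Phi_i)$.

Let $x\in K_i^+$. Since $\beta$ has infinite slope at the boundary of the ball,
$\tau-\beta$ attains its minimum over the closed ball at an interior point $x'$.
There $\mathcal M\tau\le\mathcal M\beta\le C_1$, so $\eps\tau(x')\ge1$. Hence
\[
\tau(x)\ge\tau(x')+\beta(x)-\beta(x')\ge1/\eps .
\]
In the same way $\tau\le-1/\eps$ on $K_i^-$. Now take $\eps<1/T$ so small that
$2\eps T\max|\mu|\le\sigma/n$. Then \eqref{stretch} follows from \eqref{mu} and
\eqref{gain}.

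\subsection{Step 4: the contradiction}

Starting from $(\bar g,\bar\psi)$, apply Step 3 for $i=1,\dots,n$ in turn. We obtain
a map $\tau=(\tau_1,\dots,\tau_n)$, the metric $g=\bar g+\sum d\tau_i^2$ and a
weight $\psi$. By \eqref{start} and \eqref{stretch},
\[
S(g,\psi)\ge\sigma\qquad\text{on }K_T:=K\cap\{\max_i|\tau_i|<T\}.
\]
Every point of $\partial K$ lies in some $K_i^\pm$, where $|\tau_i|>T$ and
$\tau_i\Phi_i>0$. So $K_T$ is open. Moreover the linear homotopy from $\Phi$ to
$\tau$ has no zero on $\partial K$, so $\tau|_K$ has degree $\deg\Phi\neq0$ over
$0$.

Choose a compact smooth domain $X\subset K_T$ whose interior contains
$K\cap\{\max|\tau_i|\le T/2\}$. Let $F_i$ be $2\tau_i/T$ truncated at $\pm1$. Then
$F$ maps $(X,\partial X)$ to the cube and its boundary, with nonzero degree on some
component of $X$. Since $|\nabla\tau_i|_g\le1$, opposite faces are at distance at
least $T$. Theorem~\ref{thm-cube} gives $\sigma\le4\pi^2n/T^2$, which is false for
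large $T$. This proves Lemma~\ref{lem-osc}. \qed

\end{document}
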